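\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.2cm,right=2.2cm,top=2.2cm,bottom=2.2cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\partial}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\uu}{\underline u}
\newcommand{\uH}{\underline H}
\newcommand{\uv}{\underline v}
\newcommand{\tb}{\widetilde b}
\newcommand{\tJ}{\widetilde J}
\newcommand{\sA}{\mathsf A}
\newcommand{\sF}{\mathsf F}
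\newcommand{\sk}{\mathsf k}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}}

\title[Singularities of unstable current-vortex sheets]
{Singularity formation for unstable current-vortex sheets in incompressible magnetohydrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We perturb an arbitrary planar current-vortex sheet that violates the Syrovatski\u\i\ condition by a small generic trigonometric polynomial in an unstable direction. We compute the lifespan of the analytic solution up to an error that vanishes with the amplitude, and we prove that the front ends with a singularity of order $3/2$. The velocity and the magnetic field stay close to their planar values. The current density inside the plasma, initially zero, blows up logarithmically on each side where the field has a component along the wave vector.
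\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

A current-vortex sheet is a surface across which the tangential velocity and magnetic field of an ideal plasma jump. We take it to be the graph of a function $f(t,x')$, called the front, with $x'\in(\R/2\pi\Z)^2$. The two plasmas fill $\Omega^\pm(t)=\{x_3\gtrless f(t,x')\}$ and have constant densities $m^\pm>0$, normalized by $m^++m^-=1$. Let $u$ be the velocity, $H$ the magnetic field measured as an Alfv\'en velocity, and $q$ the total pressure divided by the density. With $N=(-\nabla' f,1)$, the equations are
\begin{equation}\label{mhd}
\left\{
\begin{array}{rl}
\p_tu^\pm+(u^\pm\cdot\nabla)u^\pm-(H^\pm\cdot\nabla)H^\pm+\nabla q^\pm=0,&\text{ in }\Omega^\pm(t),\\[.5ex]
\p_tH^\pm+(u^\pm\cdot\nabla)H^\pm-(H^\pm\cdot\nabla)u^\pm=0,&\text{ in }\Omega^\pm(t),\\[.5ex]
\nabla\cdot u^\pm=\nabla\cdot H^\pm=0,&\text{ in }\Omega^\pm(t),\\[.5ex]
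\p_tf=u^\pm\cdot N,\quad H^\pm\cdot N=0,\quad m^+q^+=m^-q^-,&\text{ on the front}.
\end{array}
\right.
\end{equation}
As $x_3\to\pm\infty$, the pressure stays bounded and $(u^\pm,H^\pm)$ tends to a pair of constant horizontal vectors $(\uu^\pm,\uH^\pm)$. These constants and $f=0$ form a solution, the \emph{planar sheet}.

Pierre \cite{Pi} solved \eqref{mhd} for a short time with analytic data and no stability assumption, for equal densities and between two walls. His lower bound on the lifespan depends on an analytic norm, and he ends by discussing how to improve it. Here we determine, near every unstable planar sheet, how long analytic solutions live and how they break down.

\subsection{Background}

A normal mode with horizontal wave vector $k$ grows at the rate $\sigma(k)$ given by
\[
\sigma(k)^2=m^+m^-\big((\uu^+-\uu^-)\cdot k\big)^2-m^+(\uH^+\cdot k)^2-m^-(\uH^-\cdot k)^2 .
\]
The condition of Syrovatski\u\i\ \cite{Sy} says that this quadratic form is nonpositive. We call the sheet \emph{unstable} otherwise. On the strictly stable side, the \emph{a priori} estimates of \cite{CMST} were followed by local well-posedness in Sobolev spaces, due to Sun, Wang and Zhang \cite{SWZ} and, for general surfaces, to Liu and Xin \cite{LX}. Cai and Lei \cite{CL} obtained global solutions in two dimensions with a strong field.

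Most of what is known on the unstable side concerns irrotational flows without magnetic field, where the problem reduces to the Birkhoff--Rott equation for the curve alone. Analytic solutions exist locally \cite{SSBF}, and solutions with moderate regularity are automatically analytic \cite{Le,Wu}. Moore \cite{Mo1} predicted by formal asymptotics that a sine wave of amplitude $\eps$ develops a singularity of order $3/2$, at a time $t_c$ given by $1+t_c/2+\log t_c=\log(4/\eps)$ for a unit jump of velocity. The prediction is supported by computations \cite{Kr} and by further asymptotics \cite{CBT}; see \cite{BCS} for unequal densities. Caflisch and Orellana \cite{CO1} proved existence almost up to $t_c$. Singular solutions were constructed in \cite{DR,CO2} by prescribing the singularity and solving backward in time, which gives no choice of the initial data.

A magnetic field with a component along $k$ changes the nature of the problem. The Lorentz force creates vorticity and current throughout both plasmas, Alfv\'en waves carry them, and no equation for the curve alone is available. Hunter and Thoo \cite{HT} derived an amplitude equation near the onset of instability, and Matsuoka, Nishihara and Sano \cite{MNS} studied a sheet model numerically. We know of no result that decides, for the full system, whether such a field prevents Moore's singularity when it is too weak to stabilize the sheet. We show that it never does.

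\subsection{Reformulation as an evolution problem for the front and the vorticities}\label{ss-ref}

Fix an unstable sheet. The set $\{\sigma(k)^2>0\}$ is an open cone, so it contains some $k\in\Z^2$. We look for solutions that depend only on $t$, $k\cdot x'$ and $x_3$, with constant horizontal components orthogonal to $k$. After a rotation and a dilation of space and time, this is \eqref{mhd} in two variables $(x,y)$, with period $2\pi$ in $x$. From now on $\uu^\pm$ and $\uH^\pm$ are real numbers, and
\[
\sigma^2:=m^+m^-(\uu^+-\uu^-)^2-m^+(\uH^+)^2-m^-(\uH^-)^2>0,\qquad\sigma>0 .
\]
We often drop the superscripts $\pm$. With $V_1=u+H$, $V_2=u-H$ and $D_j=\p_t+V_j\cdot\nabla$, the evolution equations read
\begin{equation}\label{els}
D_2V_1+\nabla q=0,\qquad D_1V_2+\nabla q=0 .
\end{equation}
Put $\uv_1=\uu+\uH$ and $\uv_2=\uu-\uH$.

A \emph{state} is a triple $(f,g,\omega)$, where $f$ and $g$ have zero mean and $\omega=(\omega_j^\pm)$ consists of four exponentially decaying functions on $\Omega^\pm$. It determines $V_j$ by
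\[
\nabla\cdot V_j=0,\qquad \curl V_j=\omega_j,\qquad V_j\cdot N=g,\qquad V_j\to(\uv_j,0)\ \text{ at infinity}.
\]
On the front we write $V_j=(v_j,\,g+v_jf_x)$, $\cM=(v_1+v_2)g_x+v_1v_2f_{xx}$ and $\p_N=N\cdot\nabla$. The state then determines a bounded pressure, up to a constant, by
\begin{equation}\label{press}
\Delta q^\pm=-\tr(\nabla V_1^\pm\nabla V_2^\pm),\qquad m^+q^+=m^-q^-,\qquad \p_Nq^++\cM^+=\p_Nq^-+\cM^- .
\end{equation}
Indeed, $\tr(\nabla V_1\nabla V_2)$ is the divergence of $(V_2\cdot\nabla)V_1$, and $N\cdot(V_2\cdot\nabla)V_1=\cM-(gv_1)_x$ on the front. Hence \eqref{press} is solvable, and $\p_Nq+\cM$ has zero mean. Following \cite{SWZ}, we replace \eqref{mhd} by
\begin{equation}\label{front}
f_t=g,\qquad g_t+m^+\cM^++m^-\cM^-=S:=-m^+\p_Nq^+-m^-\p_Nq^-,
\end{equation}
together with the curl of \eqref{els}. The two problems are equivalent. For a solution of the new one, $D_2V_1+\nabla q$ has zero curl, zero divergence and limit zero, and its normal trace is $g_t+\cM+\p_Nq=0$. It therefore vanishes, and so does $D_1V_2+\nabla q$.

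\subsection{A complex formulation of the problem}

As in the method of Vekua \cite{Ve}, we treat $\zeta=x+iy$ and $\eta=x-iy$ as independent complex variables. For a field $V=(V^x,V^y)$ we set
\[
V^\zeta=V^x+iV^y,\qquad V^\eta=V^x-iV^y,\qquad b=\p_\eta V^\zeta,\qquad \tb=\p_\zeta V^\eta .
\]
Then $\p_\zeta V^\zeta=-\p_\eta V^\eta=i\omega/2$ and $D_j=\p_t+V_j^\zeta\p_\zeta+V_j^\eta\p_\eta$. The vorticity and pressure equations become
\begin{equation}\label{vort}
D_2\omega_1=-D_1\omega_2=-i\big(b_2\tb_1-b_1\tb_2\big),\qquad
4q_{\zeta\eta}=\tfrac12\omega_1\omega_2-b_1\tb_2-b_2\tb_1 .
\end{equation}
We also continue $f$ and $g$ to complex values $z$ of $x$. The front becomes the complex curve $(\zeta,\eta)=(Z,Y)$, where $Z=z+if$ and $Y=z-if$. We single out the traces $r_j^+=(V_j^+)^\eta(Z,Y)$ and $r_j^-=(V_j^-)^\zeta(Z,Y)$, because they remain regular for $\Im z>0$. They give
\begin{equation}\label{vr}
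v_j^\pm=\frac{r_j^\pm\pm ig}{1\mp if_z}.
\end{equation}
Differentiating $V^\zeta=vZ_z+ig$ and $V^\eta=vY_z-ig$ along the curve and eliminating $v_z$, we find
\begin{equation}\label{bb}
Y_z^2\,b-Z_z^2\,\tb=2i(g_z+vf_{zz})-iZ_zY_z\,\omega .
\end{equation}

\subsection{Main theorem}

We call a solution \emph{analytic} if, uniformly on compact time intervals, the front and the fields extend holomorphically to a complex neighbourhood of fixed size of their domains, on which the fields tend exponentially to their planar values. Define
\[
\lambda=m^+\uu^++m^-\uu^--i\sigma,\qquad
\Lambda=\frac{2m^+}{\sigma}(\lambda-\uv_1^+)(\lambda-\uv_2^+).
\]
Since $\lambda$ is not real, $\Lambda\ne0$.

\begin{thm}\label{main}
Consider any unstable planar sheet. Let $F$ and $G$ be real trigonometric polynomials with zero mean and degree at most $n$, and let $\widehat F$, $\widehat G$ be their coefficients of $e^{-inx}$. Assume that
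\[
\fa:=\frac{n\Lambda}{2\sigma}\big(\widehat G-in\bar\lambda\widehat F\big)\neq0 .
\]
For small $\eps>0$, the analytic solution with initial state $(\eps F,\eps G,0)$ has a finite lifespan $T$, and the following holds.
\begin{enumerate}
\item[(i)] The lifespan satisfies $\ \eps|\fa|\,T\,e^{n\sigma T+1}=1+O(1/T)$, and $T\to\infty$ as $\eps\to0$.
\item[(ii)] The $C^{1/2}$ norms of $f_x$, $u^\pm-(\uu^\pm,0)$ and $H^\pm-(\uH^\pm,0)$ are $O(1/T)$ on $[0,T)$. The front converges in $C^1$ as $t\to T$. Its limit is analytic except at a set of at least one and at most $n$ points per period.
\item[(iii)] At each such point $x_*$ there are complex numbers $\lambda_*=\lambda+O(1/T)$ and $C_*=-\sqrt{2/n}\,(\Lambda T)^{-1}(1+O(1/T))$ such that, with $\varpi=i\big(x-x_*+\lambda_*(T-t)\big)$ and $t\le T$,
\begin{equation}\label{curv}
f_{xx}(t,x)=\Re\big(C_*\varpi^{-1/2}\big)+O\big(|\varpi|^{-3/8}\big)\qquad\text{as }\varpi\to0 .
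\end{equation}
\item[(iv)] The current density of each plasma, evaluated at the front, satisfies
\begin{equation}\label{curr}
\curl H^\pm=\pm c^\pm\log\frac1{|\varpi|}+O(1),\qquad
c^\pm=2\sigma|C_*|^2\big(\uH^\pm+O(1/T)\big)\sum_{j=1,2}\frac1{|\lambda-\uv_j^\pm|}.
\end{equation}
\end{enumerate}
Powers are principal values. The remainders $O(|\varpi|^{-3/8})$ and $O(1)$ may depend on $\eps$.
\end{thm}

Thus the maximal curvature is of order $(T-t)^{-1/2}$, and $f(T,\cdot)$ differs from its tangent at $x_*$ by
\[
-\tfrac43\Re\big(C_*(i(x-x_*))^{3/2}\big)+O\big(|x-x_*|^{13/8}\big).
\]
The constant $c^\pm$ is nonzero when $\uH^\pm\ne0$. Theorem \ref{general} below shows that the conclusions persist under small analytic perturbations of the data, including rotational ones. For $m^\pm=\frac12$, $\uH^\pm=0$, $\uu^\pm=\mp\frac12$, $F=\sin x$ and $G=0$, we get $\sigma=\frac12$ and $\fa=\frac14$, so (i) agrees with Moore's formula.

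\begin{rmk}
Take $\eps=e^{-\sqrt j}$ and contract space and time by the integer $j$. The resulting data tend to the planar sheet in every Sobolev norm, and their curvature blows up at times that tend to zero. So near an unstable sheet no Sobolev norm bounds the lifespan from below, in contrast with the strictly stable case of \cite{SWZ}.
\end{rmk}

\begin{rmk}\label{uniq}
Analytic solutions are unique. Flatten the two fronts, and measure the difference $\Delta$ of two solutions in $H^{7/2}$ for the front and $H^3$ for the fields. The energy estimate for \eqref{els} and elliptic regularity for \eqref{press} lose one derivative, in $x$ only: $\frac{d}{dt}\|\Delta\|\le C(\|\Delta\|+\|\p_x\Delta\|)$. The Fourier coefficients of $\Delta$ in $x$ decay exponentially, so $\|\p_x\Delta\|\le C\|\Delta\|\log(2+1/\|\Delta\|)$. Osgood's lemma applies.
\end{rmk}

\subsubsection*{Strategy of the proof}
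For $\Im z>0$, equation \eqref{front} is a quasilinear system with two complex characteristic speeds. One family of characteristics focuses into a square-root branch point, which travels down to the real axis. For vortex sheets this picture goes back to Moore \cite{Mo2}; see also \cite{CO1,COS,CBT}. We have to control the terms that the picture neglects until the branch point arrives, and to include the two plasmas. To do so, we continue the vorticities to a product of two plane domains, whose boundary is crossed transversally by the Alfv\'en waves. Transversality recovers the derivative that is lost because $\p_\zeta\p_\eta$ is not elliptic there.

Section \ref{s-sketch} sets up a continuity argument. Section \ref{s-geo} describes the domain of analyticity, and Section \ref{s-ell} estimates the fields and the pressure at a fixed time. Section \ref{s-ex} constructs the solution, and Section \ref{s-sing} analyses its singularity.

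\section{Sketch of proof}\label{s-sketch}

\step{Normalization.} We pass to the frame moving at speed $\Re\lambda$, multiply lengths by $n$ and times by $n\sigma$. The period becomes $2\pi n$, and $\lambda=-i$, $\sigma=1$. For small $\delta>0$ put
\[
\psi(z)=Ae^{-iz},\qquad A=4\delta e^{-1/\delta}.
\]
We say that a holomorphic function of $(\zeta,\eta)$ is \emph{decaying} if it is $2\pi n$-periodic in each variable and tends to zero when either variable goes to infinity in the imaginary direction.

\begin{thm}\label{general}
Fix $M>0$. Suppose that $f_0$ and $g_0$ are holomorphic for $|\Im z|<\delta^{-1}+3$ and bounded there by $M\delta$, and that
\begin{equation}\label{data}
\Big|\frac{\Lambda}{2i}\,(g_0'+if_0'')+\psi\Big|\le M\delta^2\qquad\text{for }0\le\Im z<\delta^{-1}+2 .
\end{equation}
Suppose that the initial vorticities $\omega_j^\pm$ are holomorphic, decaying and bounded by $M\delta^2$ on the set where $\pm\Im\zeta$ and $\mp\Im\eta$ exceed $-\delta^{-1}-3$. If $\delta$ is small enough, then the lifespan satisfies $ATe^{T+1}=1+O(\delta)$, and \textup{(ii)--(iv)} hold with $C_*=-\sqrt2\,(\Lambda T)^{-1}(1+O(\delta))$.
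\end{thm}

Theorem \ref{main} follows. After a translation we have $\fa>0$, and we define $\delta$ by $A=\eps\fa/(n\sigma)$. The top harmonic then cancels $\psi$ in \eqref{data}, and the other harmonics are $O(\delta e^{-1/(n\delta)})$.

Below, $K$ is a large constant chosen in Section \ref{s-ex}, and $\nu\in(0,\frac12)$ is a regularization parameter that will tend to zero. The constants in $\lesssim$, $\approx$ and $O(\cdot)$ may depend on the planar sheet, $n$, $M$ and $K$, but not on $\delta$, $\nu$ or $t$. We choose $\delta$ small after $K$.

\step{Holomorphic states.} Let $\kappa_0=(10+10\max|\uv_j^\pm|)^{-1}$. A \emph{profile} is a positive $2\pi n$-periodic function $\varphi$, with Lipschitz constant at most $\kappa_0$, such that $\varphi\ge c_0\dist(\cdot,\mathcal X)$ for a periodic set $\mathcal X\subset\R$ with $n$ points per period. The constant $c_0>0$ is fixed in Lemma \ref{geo}. We regard $\varphi$ as a function of $\Re z$ and define
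\begin{gather*}
\cG=\{|\Im z|<\varphi\},\qquad \cG^+=\{0\le\Im z<\varphi\},\qquad d=\min\varphi,\qquad\delta_1=\delta e^{-d/n},\\
\rho=\min(1,\varphi),\qquad \varrho=\min(1,\varphi-|\Im z|),\qquad \vartheta(s)=e^{-s/n}\min(1,s)^{-1/2}.
\end{gather*}

Suppose that $U=(f_z,g)$ is holomorphic in $\cG$ with $|f|+|U|\le\delta^{1/2}$. Then $Z$ and $Y$ are bi-Lipschitz on $\cG$. Let $\cO$ be the region below the image under $Y$ of the upper boundary of $\cG$, and let
\[
\cP^+=\{(\zeta,\eta):\ \bar\zeta\in\cO,\ \eta\in\cO\}.
\]
We denote by $\ell_1$ and $\ell_2$ the vertical distances from $\bar\zeta$ and $\eta$ to $\p\cO$. At the point $(Z(z),Y(z))$ they are comparable to $\varphi+\Im z$ and $\varphi-\Im z$ respectively, and differ from these by $O(1)$. The domain $\cP^-$ is defined through the symmetry $y\mapsto-y$, which exchanges $\zeta$ with $\eta$ and $Z$ with $Y$. By this symmetry, it suffices to write estimates for the upper plasma. We speak of a \emph{holomorphic state over $\varphi$} if, in addition, the $\omega_j^\pm$ extend to decaying holomorphic functions on $\cP^\pm$.

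For such a state, each field of the upper plasma has the form
\begin{equation}\label{split}
V^\eta=\mathcal F(\zeta)+\Theta(\zeta,\eta),\qquad \Theta=-\frac i2\int_{-i\infty}^{\eta}\omega(\zeta,\eta')\,d\eta',
\end{equation}
with $\mathcal F$ holomorphic in $\Omega^+$ and $\mathcal F(i\infty)=\uv$. Since $Z$ maps $\cG^+$ into the closure of $\Omega^+$, the trace $r$ is holomorphic in the upper half of $\cG$. Write $\Psi^*(z)=\overline{\Psi(\bar z)}$. The boundary condition is
\begin{equation}\label{refl}
Z_z\,r=Y_z\,r^*-2ig .
\end{equation}
By Schwarz reflection, it extends $r$ to $\cG$, hence $\mathcal F$ to all $\zeta$ with $\bar\zeta\in\cO$, hence $V$ to $\cP^+$.

\step{The two families of waves.} Equation \eqref{front} has the form $U_t+\sA U_z=(0,S)$. The eigenvalues $\lambda_1,\lambda_2$ of $\sA$ are the roots $\tau$ of $\sum_\pm m^\pm(\tau-v_1^\pm)(\tau-v_2^\pm)$, and the eigenvectors are $e_j=(1,-\lambda_j)$. By \eqref{vr}, they are holomorphic functions of $(U,r)$ near $(0,\uv)$, where $\lambda_1=-i$ and $\lambda_2=i$.

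Put $\Lambda_1=e_1\cdot\nabla_U\lambda_1$. At $(0,\uv)$ we have $e_1\cdot\nabla_Uv_j^\pm=\pm i(\uv_j^\pm-\lambda)$. So the derivative of the above polynomial along $e_1$, at $\tau=\lambda$, is $4im^+(\lambda-\uv_1^+)(\lambda-\uv_2^+)$, while its derivative in $\tau$ is $-2i$. Therefore
\[
\Lambda_1(0,\uv)=\Lambda\neq0 .
\]
Every unstable sheet is thus genuinely nonlinear in the sense of Lax.

As in John \cite{Jo}, we write $U_z=w_1e_1+w_2e_2$ and $L_j=\p_t+\lambda_j\p_z$. Then
\begin{equation}\label{LU}
L_1U=(\lambda_1-\lambda_2)w_2e_2+(0,S),\qquad L_2U=(\lambda_2-\lambda_1)w_1e_1+(0,S).
\end{equation}
We have $f_{zz}=w_1+w_2$, $g_z=-\lambda_1w_1-\lambda_2w_2$ and $g_t=S+\lambda_1^2w_1+\lambda_2^2w_2$. Equating mixed derivatives gives
\begin{equation}\label{waves}
\p_tw_1+\p_z(\lambda_1w_1)=-\p_tw_2-\p_z(\lambda_2w_2)=\cD:=\frac{S_z+w_1L_1\lambda_1+w_2L_2\lambda_2}{\lambda_2-\lambda_1}.
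\end{equation}
On the real axis, $\lambda_2=\bar\lambda_1$ and $w_2=\bar w_1$.

\step{Labels.} The \emph{label} $\alpha$ of $(z,t)$ is the initial point of the $L_1$-characteristic through it. For the following functions of $(\alpha,t)$, the subscript $t$ means $L_1$:
\[
J=\frac{\p z}{\p\alpha},\qquad W=Jw_1,\qquad \sk=\p_z\lambda_1-\Lambda_1w_1,\qquad I=\int_0^t\sk\,ds,\qquad \tJ=e^{-I}J .
\]
The factor $e^{-I}$ plays the role of the integrating factor of Lax \cite{La}. From $J_t=J\p_z\lambda_1$ and \eqref{waves} we get
\begin{equation}\label{JW}
W_t=J\cD,\qquad \tJ_t=e^{-I}\Lambda_1W .
\end{equation}
We shall see that $\tJ_t$ stays close to $-\psi(\alpha)$, so we define the error $E$ by $\tJ=1-t\psi(\alpha)+E$.

Define real functions $a(t)$ and $\mu(t)$ by
\[
\psi(ia(t))=\min\Big(\frac{4\delta}{1+\delta t},\frac{1-\nu}{t}\Big),\qquad \mu(t)=t\,\psi(ia(t)).
\]
Then $a(0)=1/\delta$, and $\mu=1-\nu$ for $t\ge1/(3\delta)$. For $t\le2/\delta$ we have $-7\delta\le a'\le-\delta/3$ and $0\le\mu'\le4\delta$. We absorb the error into a \emph{corrected label}
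\begin{equation}\label{beta}
\beta=\alpha-ia(t)-i\log(1+E),\qquad\text{so that}\qquad J=e^I(1+E)\big(1-\mu e^{-i\beta}\big).
\end{equation}
The zeros of $J$ are now explicit, and we can prescribe the domain in the variable $\beta$. For $0\le\mu\le1$, let $y_\mu(x)\in[0,2]$ be the unique nonnegative solution of $y=\mu(1-e^{-y}\cos x)$. For a small fixed $\kappa>0$, set
\[
\cC_\mu=\big\{\beta:\ \Im\beta<-y_\mu(\Re\beta)+\kappa\dist(\Re\beta,2\pi\Z)\big\}.
\]

\begin{definition}
A solution on $[0,t_1]$, with $t_1\le2/\delta$, is \emph{admissible} if it is a holomorphic state over profiles $\varphi(\cdot,t)\ge\nu^2$ that depend continuously on $t$, if $|r-\uv|\le\delta^{1/2}$ in $\cG^+(t)$, and if the following holds.
\begin{enumerate}
\item[(A1)] Backward $L_1$-characteristics from $\cG^+(t)$ remain in $\cG^+$. The function $\beta(\cdot,t)$ maps $\cG^+(t)$ into $\cC_{\mu(t)}$, and maps its upper boundary homeomorphically onto $\p\cC_{\mu(t)}$.
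\item[(A2)] $|I|+|E|+|E_\alpha|+\delta^{-1}|E_t|\le\delta^{1/2}$ in $\cG^+(t)$.
\item[(A3)] $|J|\,|U_z|\le K\delta$ in $\cG^+(t)$.
\item[(A4)] $|\nabla_{\zeta,\eta}\,\omega|\le\delta^{3/2}\vartheta(\ell_1)\vartheta(\ell_2)$ in $\cP^\pm(t)$.
\end{enumerate}
\end{definition}

The aim of Sections \ref{s-geo}--\ref{s-ex} is to show that an admissible solution exists until $d=\nu^2$.

\section{Geometry of the domain of analyticity}\label{s-geo}

\subsection{The model domain}

Let $B_\mu(\beta)=\beta-i\mu(e^{-i\beta}-1)$, so that $B_\mu'=1-\mu e^{-i\beta}$. The domain $\cC_\mu$ is chosen so that $B_\mu(\p\cC_\mu)$ is almost flat. This is what will make all Alfv\'en waves transversal to the boundary.

\begin{lemma}\label{model}
For small $\kappa$, the following holds with absolute constants.
\begin{enumerate}
\item[(a)] $y_\mu(x)$ is Lipschitz in $(x,\mu)$ and nondecreasing in $\mu$.
\item[(b)] If $\beta\in\overline{\cC_\mu}$ and $|\Re\beta|\le\pi$, then $|B_\mu'|\approx1-\mu+\min(1,|\beta|)$. If also $|\beta|\le1$, then $|B_\mu|\lesssim|B_\mu'|^2$.
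\item[(c)] $B_\mu(\p\cC_\mu)$ is a graph of slope $O(\kappa)$. On the arc $|\Re\beta|\le\pi$ of $\p\cC_\mu$ we have $\Im B_\mu\gtrsim\kappa|B_\mu|$.
\end{enumerate}
\end{lemma}

\begin{proof}
By continuity we may assume $j:=1-\mu>0$. Let $|x|\le\pi$, $y=y_\mu(x)$ and $\beta_0=x-iy$. The equation for $y$ says that $B_\mu(\beta_0)$ is real, and gives $B_\mu'(\beta_0)=j+y+i\mu e^{-y}\sin x$. For $\mu\ge\frac12$ it also gives
\[
e^{-y}(1-\cos x)=jy/\mu+e^{-y}-1+y\le 2jy+y^2/2 .
\]
Hence $j+y\gtrsim j+|x|$, which is trivially true for $\mu\le\frac12$ as well. Now (a) follows from
\[
\p_xy=\frac{\mu e^{-y}\sin x}{j+y},\qquad \p_\mu y=\frac{1-e^{-y}\cos x}{j+y}=\frac{y/\mu}{j+y}.
\]

For $\Im\beta\le0$ we have $|B_\mu'|\ge\max(j,\frac12|1-e^{-i\beta}|)$. Raising $\beta$ by at most $\kappa|x|$ changes $B_\mu'$ by $O(\kappa|x|)$. This proves the first claim of (b), and integration from $0$ proves the second.

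The boundary point above $\beta_0$ is $\beta=\beta_0+i\kappa|x|$. The tangent to the image curve is $B_\mu'(\beta)(1-i\p_xy\pm i\kappa)$. It is real and positive when $\kappa=0$, and each factor changes by a relative amount $O(\kappa)$. Finally, integrating $\Re B_\mu'$ from $\beta_0$ to $\beta$ gives $\Im B_\mu(\beta)\gtrsim\kappa|x|(j+|x|)\gtrsim\kappa|B_\mu(\beta)|$.
\end{proof}

We fix $\kappa\le1/\pi$ so that the slope in (c) is at most $\kappa_0/4$.

\subsection{The domain of an admissible solution}

For $k\in\Z$, let $X_k(t)$ be the point of the upper boundary of $\cG(t)$ where $\beta=2\pi k$.

\begin{lemma}\label{geo}
For an admissible solution, $\varphi$ has Lipschitz constant at most $\kappa_0/2$, and
\begin{gather}
\varphi(x)\approx\min_k|x-X_k|,\qquad d=\min_k\Im X_k,\qquad \varphi_t=-1+O\big(\delta+\sup|\lambda_1+i|\big),\label{phi}\\
\varrho\lesssim|J|^2\lesssim\rho\quad\text{ in }\cG^+.\label{Jb}
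\end{gather}
The constants do not depend on $K$ or $c_0$. We can therefore fix $c_0$ so that $\varphi\ge2c_0\min_k|x-X_k|$.
\end{lemma}

\begin{proof}
Let $\xi=B_\mu(\beta)$. By \eqref{beta} and (A2),
\begin{equation}\label{xi}
\xi_z=\frac{e^{-I}}{1+E}\Big(1-\frac{iE_\alpha}{1+E}\Big)=1+O(\delta^{1/2}).
\end{equation}
Thus $\xi-2\pi k=(1+O(\delta^{1/2}))(z-X_k)$. Lemma \ref{model}(c) gives the bound on the slope. It also gives $\Im(z-X_k)\gtrsim|z-X_k|$ on the boundary arc $|\Re\beta-2\pi k|\le\pi$, and the first two claims of \eqref{phi} follow.

A boundary point with fixed $\Re\beta$ has velocity $\lambda_1+O(\delta|J|)$, because $L_1\beta$ and $\frac{d}{dt}y_\mu$ are $O(\delta)$. This is the third claim.

If $|\beta-2\pi k|\le1$ for some $k$, Lemma \ref{model}(b) gives $|J|^2\gtrsim|z-X_k|\gtrsim\varrho$. Otherwise $|J|\approx1$. In the other direction, $J$ and $\p_z\big(B_\mu'(\beta)^2\big)$ are bounded, so $|J|^2\lesssim\min(1,(1-\mu)^2+\varphi)$. If $\varphi\le1$ somewhere, then $t\ge1/(3\delta)$ and $(1-\mu)^2=\nu^2\le\varphi$.
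\end{proof}

\begin{lemma}\label{disc}
Let $\alpha$ be the label of a point of $\cG^+(t)$ and let $0\le s<t$. Then the disc with centre $\alpha$ and radius $c\delta(t-s)$ consists of labels of points of $\cG^+(s)$, for a constant $c>0$.
\end{lemma}

\begin{proof}
Along the characteristic, $\beta+ia$ moves at speed $O(\delta^{3/2})$. The Lipschitz boundary of $ia+\cC_\mu$ moves down at speed at least $\delta/3$. So at time $s$ the point is at distance $\gtrsim\delta(t-s)$ from the upper boundary in the variable $\beta$, and hence in the variable $\alpha$. Its height above the real axis is at least $(t-s)/2$, and $J$ is bounded. Therefore $z(\cdot,s)$ can be continued to the whole disc without reaching either boundary.
\end{proof}

\section{Analytic estimates of the fields and of the total pressure}\label{s-ell}

In this section time is fixed. We consider any holomorphic state over a profile such that
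\begin{equation}\label{hyp}
|U_z|\lesssim\delta\varrho^{-1/2},\qquad |\nabla\omega|\le\delta^{3/2}\vartheta(\ell_1)\vartheta(\ell_2).
\end{equation}

\begin{prop}\label{ell}
In $\cP^+$ we have
\begin{equation}\label{bulk}
|V-(\uv,0)|\lesssim\delta,\qquad|\tb|+|\omega|\lesssim\delta\vartheta(\ell_1),\qquad|b|+|\omega|\lesssim\delta\vartheta(\ell_2),
\end{equation}
and symmetrically in $\cP^-$. In $\cG^+$, with $Q^+=2Z_z\,q^+_\zeta(Z,Y)$ and $Q^-=2Y_z\,q^-_\eta(Z,Y)$, we have
\begin{gather}
|r-\uv|\lesssim\delta_1,\qquad |r_z|+|Q^\pm|\lesssim\delta_1\rho^{-1/2},\label{rb}\\
|S|\lesssim\delta\delta_1\rho^{-1/4},\qquad |S_z|\lesssim\delta_1\rho^{-1/2}|U_z|+\delta\delta_1\rho^{-5/4}.\label{Sb}
\end{gather}
\end{prop}

\subsection{Cauchy integrals}

A bounded periodic holomorphic function with zero mean in a strip decays like $e^{-s/n}$ at distance $s$ from the edges. Hence $|U_z|\lesssim\delta\vartheta(\varphi-|\Im z|)$. By integration, $f$ and $U$ are $O(\delta)$ in $C^{1/2}(\cG)$. In the region $\cB=\{|\Im z|\le\rho/2\}$ we have $|U|\lesssim\delta_1$ and $|U_z|\lesssim\delta_1\rho^{-1/2}$.

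Let $\Sigma$ be one period of the lower edge of $\cB$. The projection $P$ onto strictly positive frequencies is given, above $\Sigma$, by
\[
P\Psi(z)=\int_\Sigma\cK(z-z')\Psi(z')\,dz',\qquad \cK(z)=\frac1{2\pi n}\,\frac1{e^{-iz/n}-1}.
\]
Write $\langle z\rangle=\min(1,\dist(z,2\pi n\Z))$. For $z\in\cG^+$ and $z'\in\Sigma$ we have $\langle z-z'\rangle\gtrsim\rho(z)+\langle\Re(z-z')\rangle$. Moreover $\rho\gtrsim\dist(\cdot,\mathcal X)$. By rearrangement, for $0\le s<1$ and $p+s>1$,
\begin{equation}\label{int}
\int_\Sigma\langle z-z'\rangle^{-p}\rho(z')^{-s}\,|dz'|\lesssim\rho(z)^{1-p-s}.
\end{equation}
For $p=s=\frac12$ the integral is $\lesssim\log(2/\rho)\lesssim\rho^{-1/4}$.

The next lemma says that a function which depends weakly on $\eta$ has a trace with mostly positive frequencies.

\begin{lemma}\label{cauchy}
Let $\Phi(\zeta,\eta)$ be holomorphic and periodic in each variable, for $\zeta$ on or above $Z(\Sigma)$ and $\eta\in\cO$. Assume that $\Phi\to0$ as $\Im\zeta\to\infty$ and that $|\Phi_\eta|\le\fm\,\delta\,\vartheta(\ell_1)\vartheta(\ell_2)$. Let $p\in\{1,2\}$, $\Psi=Z_z^p\,\Phi(Z,Y)$ and $\fn=\sup_\cB\rho^{1/2}|\Psi|$. Then in $\cG^+$, for $k=0,1$,
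\[
\big|Z_z^{p+k}(\p_\zeta^k\Phi)(Z,Y)-\p_z^kP\Psi\big|\lesssim(\delta\fn+\fm\delta_1)\,\rho^{-1/4-k}.
\]
\end{lemma}

\begin{proof}
Let primes denote values at $z'$. Cauchy's formula in $\zeta$, with $\eta=Y(z)$ fixed, gives
\[
(\p_\zeta^k\Phi)(Z,Y)=\int_\Sigma\cK^{(k)}(Z-Z')\,\Phi(Z',Y)\,Z_z'\,dz' .
\]
Integrating $\Phi_\eta$, we get $|\Phi(Z',Y)-\Phi(Z',Y')|\lesssim\fm\delta_1\rho(z')^{-1/2}\langle z-z'\rangle^{1/2}$. The $C^{1/2}$ bound on $f_z$ gives
\[
\big|Z_z^{p+k}(Z_z')^{1-p}\,\cK^{(k)}(Z-Z')-\cK^{(k)}(z-z')\big|\lesssim\delta\langle z-z'\rangle^{-k-1/2}.
\]
We conclude by \eqref{int} with $s=\frac12$.
\end{proof}

\begin{lemma}\label{rh}
Let $\Psi$ be periodic and holomorphic in $\cG$. Suppose that $|\Psi-\Psi^*|\le c_1\rho^{-1/2}$ in $\cB$ and $|\Psi-P\Psi|\le c_2\rho^{-1/4}$ in $\cG^+$. Then
\[
\big|\p_z^k\big(P\Psi-P(\Psi-\Psi^*)\big)\big|\lesssim c_2\rho^{-1/4-k}\ \text{ in }\cG^+\quad(k=0,1),\qquad
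|\Psi|\lesssim(c_1+c_2)\rho^{-1/2}\ \text{ in }\cG^+\cup\cB .
\]
\end{lemma}

\begin{proof}
The function $(P\Psi)^*$ has only negative frequencies, so $P\Psi=P(\Psi-\Psi^*)+P\big((\Psi-P\Psi)^*\big)$. Apply \eqref{int} to both terms. In the lower half of $\cB$, use $\Psi=\Psi^*+(\Psi-\Psi^*)$.
\end{proof}

\subsection{Proof of Proposition \ref{ell}}\leavevmode

\step{Step 1: the fields.} Integrating \eqref{hyp} vertically in either variable, we find for the terms of \eqref{split}
\[
|\omega|\lesssim\delta^{3/2}\min\big(\vartheta(\ell_1),\vartheta(\ell_2)\big),\qquad
|\Theta|\lesssim\delta^{3/2}e^{-\ell_1/n},\qquad|\nabla\Theta|\lesssim\delta^{3/2}\vartheta(\ell_1).
\]
Since $\tb_\eta=-i\omega_\zeta/2$, Lemma \ref{cauchy} applies to $\Phi=\tb$ with $p=2$ and $\fm=\delta^{1/2}$. The number $\fn$ is finite, because $\cB$ is compact in $\cG$ modulo the period.

The integral of $(\mathcal F-\uv)\,d\zeta$ over a period of the front vanishes, and $\mathcal F'=\tb-\Theta_\zeta$. Therefore $|\mathcal F(Z)-\uv|\lesssim\fn+\delta_1$ and $|v|\lesssim1+\fn$ in $\cB$. By \eqref{bb}, Lemma \ref{rh} applies with $c_1\lesssim\delta_1(1+\fn)$ and $c_2\lesssim\delta\fn+\delta^{1/2}\delta_1$. It gives $\fn\lesssim\delta_1+\delta\fn$, so $\fn\lesssim\delta_1$.

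The maximum principle now gives $|\mathcal F-\uv|\lesssim\delta_1$ in $\Omega^+$. Cauchy's formula on $Z(\Sigma)$, estimated as in \eqref{int}, gives $|\mathcal F'|\lesssim\delta\vartheta(\ell_1)$ there. This proves the bounds on $r$ in \eqref{rb}. In the lower half of $\cG$, equation \eqref{refl} gives $|r_z|\lesssim|U_z|+\delta_1\rho^{-1/2}$, hence again $|\mathcal F'(Z)|\lesssim\delta\vartheta(\ell_1)$. This proves the bound on $\tb$ in all of $\cP^+$. The bound on $b$ follows by conjugation, and that on $V$ by integration. We also record that, by \eqref{bb}, the traces on the curve satisfy
\begin{equation}\label{trace}
|\tb|+|\omega|\lesssim\delta_1\rho^{-1/2},\qquad|b|\lesssim|U_z|+\delta_1\rho^{-1/2}\qquad\text{in }\cG^+ .
\end{equation}

\step{Step 2: the pressure.} By \eqref{vort} and \eqref{bulk}, $q_{\zeta\eta}$ extends to $\cP^+$ with $|q_{\zeta\eta}|\lesssim\delta^2\vartheta(\ell_1)\vartheta(\ell_2)$. As in \eqref{split}, $q^+_\zeta$ is the primitive in $\eta$ of this function plus a holomorphic function of $\zeta\in\Omega^+$ that vanishes at infinity. So $Q^\pm$ is holomorphic in the upper half of $\cG$.

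On the real axis, $Q^\pm=\p_x\big(q^\pm(x,f)\big)\mp i\p_Nq^\pm$. The boundary conditions in \eqref{press} therefore say that
\[
-i(m^+Q^+-m^-Q^-)=S\ \text{ is real},\qquad \Im(Q^++Q^-)=\cM^+-\cM^- .
\]
By reflection, both combinations extend to $\cG$. Hence $q_\zeta^+$ extends to $\cP^+$, and $q^-_\eta$ to $\cP^-$.

We apply Lemma \ref{cauchy} to $Q^\pm$ with $p=1$ and $\fm\lesssim\delta$, and call $\fn$ the larger of the two suprema. Lemma \ref{rh} applies to $Q^++Q^-$ with $c_1\lesssim\delta_1$, and to $S$ with $c_1=0$. In both cases $c_2\lesssim\delta(\fn+\delta_1)$. As before we get $\fn\lesssim\delta_1$, and with it the bound on $Q^\pm$. For $S$ we get
\[
|S-PS|+|PS|+\rho\,|\p_zPS|\lesssim\delta\delta_1\rho^{-1/4}.
\]
Finally,
\[
\p_zQ^+=2Z_z^2q_{\zeta\zeta}+2Z_{zz}q_\zeta+2Z_zY_zq_{\zeta\eta}.
\]
The first term is $\p_zPQ^++O(\delta\delta_1\rho^{-5/4})$ by Lemma \ref{cauchy}. The others are $O(\delta_1\rho^{-1/2}|U_z|+\delta_1^2\rho^{-1})$ by \eqref{vort} and \eqref{trace}. The same holds for $Q^-$, and \eqref{Sb} follows.\qed

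\section{Existence of the solution up to the singular time}\label{s-ex}

\subsection{Preliminary estimates}

\begin{prop}\label{apriori}
If $K$ is large and $\delta$ is small, every admissible solution satisfies
\[
|I|+|E|+|E_\alpha|+\delta^{-1}|E_t|\lesssim\delta,\qquad |J||U_z|\le K\delta/10,\qquad|\nabla\omega|\lesssim\delta^2\vartheta(\ell_1)\vartheta(\ell_2).
\]
\end{prop}

\begin{proof}
By (A3) and \eqref{Jb}, Proposition \ref{ell} applies at each time. In particular $\lambda_1+i$, $\lambda_2-i$ and $\varphi_t+1$ are $O(\delta)$. With $\chi(t)=e^{-t/n}+e^{-d(t)/n}$, this gives
\begin{equation}\label{time}
\int_0^{t}\chi\,\min(1,d)^{-3/4}\,ds\lesssim1 .
\end{equation}

\step{Step 1: the vorticities.} The curve $\p\cO$ has slope at most $2\kappa_0$ and moves with velocity $-i+O(\delta)$. Along a characteristic of $D_j$, both $\zeta$ and $\eta$ move with velocity $\uv_j+O(\delta)$. By the choice of $\kappa_0$, the distances $\ell_1$ and $\ell_2$ increase at rate at least $\frac12$ when we follow the characteristic backward. So it stays in $\cP^+$, and $\int|\nabla V|\,ds\lesssim\delta$ along it by \eqref{bulk}.

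By Cauchy's inequality, the gradient of the source term in \eqref{vort} is
\[
\lesssim\delta^2\,\vartheta(\ell_1)\vartheta(\ell_2)\big(1+\ell_1^{-1}+\ell_2^{-1}\big).
\]
We have $\int_\ell^\infty\vartheta(s)(1+s^{-1})\,ds\lesssim\vartheta(\ell)$. Differentiating \eqref{vort} and applying Gronwall's lemma, we obtain the bound on $\nabla\omega$.

\step{Step 2: the second family.} The trace of \eqref{els} gives $(\p_t+v_2^+\p_z)r_1^+=-Q^+/Z_z$, and similar equations for the other $r_j^\pm$. Hence $|r_t|\lesssim\delta_1\rho^{-1/2}$. By \eqref{LU},
\begin{equation}\label{Ll}
|L_1\lambda_1|+|L_1\Lambda_1|+|\sk|\lesssim|w_2|+\delta_1\rho^{-1/2},\qquad |L_2\lambda_2|\lesssim|w_1|+\delta_1\rho^{-1/2}.
\end{equation}
Then \eqref{waves} and \eqref{Sb} give
\[
|L_2w_2|\lesssim\big(|U_z|+\delta_1\rho^{-1/2}\big)|w_2|+\delta_1\rho^{-1/2}|U_z|+\delta\delta_1\rho^{-5/4}.
\]
Follow the $L_2$-characteristic backward from $(z,t)$ to its foot, which lies on the real axis or at time $0$. Along it, $\varphi$ and $\varphi-\Im z$ increase at rate at least $\frac12$. So $\int(|U_z|+\delta_1\rho^{-1/2})\,ds\lesssim\delta$, and
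\begin{equation}\label{foot}
|w_2(z,t)|\le2\,|w_2(\text{foot})|+O(\delta\delta_1\rho^{-1/2}).
\end{equation}
On the real axis, $|w_2|\lesssim\delta_1\rho^{-1/2}$. A foot at time $0$ has height at most $\delta^{-1}+1-t$, so there $|w_2|\lesssim\delta e^{-t/n}$, with a constant independent of $K$. We conclude that $|w_2|\lesssim\delta\chi\rho^{-1/2}$.

\step{Step 3: the first family.} We combine this bound with \eqref{JW}, \eqref{Ll}, \eqref{Sb}, (A3) and $|J|\lesssim\rho^{1/2}$. The result is
\begin{equation}\label{Jtt}
\delta|\sk|+|W_t|+|\tJ_{tt}|\lesssim\delta^2\chi\rho^{-3/4}.
\end{equation}
By \eqref{time} and \eqref{data}, it follows that
\begin{equation}\label{W}
I=O(\delta),\qquad W=w_1(\alpha,0)+O(\delta^2)=-\psi(\alpha)/\Lambda+O(\delta^2).
\end{equation}
Taylor's formula gives
\begin{equation}\label{taylor}
E(\alpha,t)=tE_0(\alpha)+\int_0^t(t-s)\,\tJ_{tt}(\alpha,s)\,ds,\qquad E_0=(\Lambda_1w_1)|_{t=0}+\psi=O(\delta^2).
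\end{equation}
Hence $E=O(\delta)$ and $E_t=O(\delta^2)$. By Lemma \ref{disc}, a derivative in $\alpha$ at time $s$ costs a factor $\lesssim(\delta(t-s))^{-1}$. The weights $t$ and $t-s$ in \eqref{taylor} cancel its singularity, and we get $E_\alpha=O(\delta)$.

\step{Step 4: the choice of $K$.} Let $C_0$ denote constants that do not depend on $K$. By \eqref{W}, $|W|\le C_0\delta$. On the real axis, \eqref{Jb} then gives $|w_2|=|w_1|\le C_0\delta\rho^{-1/2}$. By \eqref{foot}, $|w_2|\le C_0\delta\rho^{-1/2}$ in all of $\cG^+$. Using \eqref{Jb} again, we get $|J||U_z|\le C_0\delta$. We take $K=10C_0$.
\end{proof}

\subsection{Continuation}

The Cauchy--Kowalevskaya theorem would shrink the domain too fast for our purpose. We use instead the fact that all characteristics leave the domain strictly.

\begin{prop}\label{cont}
An admissible solution on $[0,t_1]$, with $t_1\ge0$ and $d(t_1)>\nu^2$, extends to an admissible solution on a longer interval $[0,t_1+\tau]$.
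\end{prop}

\begin{proof}
Here $\tau$, $c'$ and $C'$ may depend on $\delta$ and $\nu$. Since $|J|\gtrsim\nu$, the matrix $\sA_0=\sA(\cdot,t_1)$ is Lipschitz in $\cG(t_1)$.

\step{Step 1: an auxiliary domain.} Take the labels of the upper boundary of $\cG(t_1)$ and lower them by $\delta(t-t_1)/10$. Transport the corresponding points of $\cG^+(t_1)$ by the frozen field $\lambda_1(\cdot,t_1)$ during the time $t-t_1$. By \eqref{beta} and Lemma \ref{geo}, for small $\tau$ the result is the graph of a profile, and it moves with velocity $-i+O(\delta)$. Until Step 4, the symbols $\cG(t)$ and $\varrho$ refer to this profile.

The first family leaves through the upper boundary with a margin $\gtrsim\delta\nu$, and the second with a margin close to $2$. The lower boundary is symmetric. Hence
\begin{equation}\label{out}
\varrho(t-s)\ge\tfrac12\varrho(t)+c's
\end{equation}
along the backward characteristics of $\sA_0$, and of any matrix uniformly close enough to $\sA_0$.

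\step{Step 2: a scheme with delay.} For $h>0$ we solve, on successive intervals of length $h$,
\[
U_t+\sA_0U_z=\sF(t-h),\qquad \sF=(\sA_0-\sA)U_z+(0,S),
\]
and the vorticity equations in \eqref{vort} with velocities and sources evaluated at $t-h$. Times before $t_1$ are replaced by $t_1$. We subtract the mean of $U$ before forming the state at time $t$. On each interval the equations are linear, and they are solved along characteristics, first for $U$ and then for $\omega$. This preserves holomorphy, reality and decay.

We claim that \eqref{hyp} holds uniformly in $h$, with a constant for $U_z$ that is a fixed multiple of the one at time $t_1$. Assume it up to time $t-h$. Then $|U-U(t_1)|\le C'\tau^{1/2}$, and $\omega\to\omega(t_1)$ locally uniformly as $\tau\to0$. The traces $r$ are equicontinuous by \eqref{rb} and are determined by the state. So $|\sA-\sA_0|\le\epsilon(\tau)$, where $\epsilon(\tau)\to0$ independently of $h$. Cauchy's inequality gives
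\[
|\sF_z|\le C'\big(\epsilon(\tau)\varrho^{-3/2}+\varrho^{-1}\big).
\]
In the eigenbasis of $\sA_0$, the components of $U_z$ solve transport equations with bounded coupling and source $\sF_z$. By \eqref{out}, the source contributes at most $C'(\epsilon(\tau)+\tau^{1/2})\varrho^{-1/2}$. This proves the claim for $U$ if $\tau$ is small. Step 1 of the previous proof then gives $|\nabla\omega|\lesssim\delta^2\vartheta(\ell_1)\vartheta(\ell_2)$, since the delay only increases $\ell_1$ and $\ell_2$.

\step{Step 3: the limit $h\to0$.} By the theorems of Montel and Ascoli, a subsequence converges to a solution of \eqref{front} and \eqref{vort}. The subtracted mean disappears, because $\p_Nq+\cM$ has zero mean. By Paragraph \ref{ss-ref} we have solved \eqref{mhd}.

Now \eqref{waves}, \eqref{Sb} and \eqref{Ll} give $|L_jw_j|\le C'\varrho^{-1/2}(1+|w_1|+|w_2|)$. By \eqref{out}, the coefficient has integral at most $C'\tau^{1/2}$ along characteristics. We apply this on the domains $\{|\Im z|\le\varphi-\epsilon\}$, which are backward invariant and on which $U_z$ is bounded, and let $\epsilon\to0$. It follows that $U_z$ is bounded in $\cG(t)$, and that each $w_j$ changes by at most $C'\tau^{1/2}$ along its characteristics.

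\step{Step 4: the new profile.} The functions $\sk$ and $\tJ_{tt}$ are now bounded on $[t_1,t_1+\tau]$, and the upper boundary of the set of labels moves down at speed $\delta/10+o(1)$. So Lemma \ref{disc} and \eqref{taylor} still apply. Proposition \ref{apriori} at time $t_1$ then implies (A2) and (A3) for small $\tau$.

In the variable $\beta+ia$, the auxiliary boundary moves down at speed $\delta/10+O(\delta^{3/2})+o(1)$. The curve $ia+\p\cC_\mu$ moves down at speed at least $\delta/3$. The curve $\{\beta\in\p\cC_\mu\}$ therefore lies inside the auxiliary domain for $t>t_1$. By \eqref{xi} it is the graph of a profile, and the region below it is backward invariant as in Lemma \ref{disc}. The restriction of the solution to this region is admissible.
\end{proof}

The initial state is admissible over $\varphi=\delta^{-1}+\kappa\dist(\cdot,2\pi\Z)$. The bounds of Proposition \ref{apriori} pass to the endpoint of any interval of admissibility. We thus obtain an admissible solution up to the time $T_\nu=\delta^{-1}+O(1)$ at which $d=\nu^2$.

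\section{Description of the singularity}\label{s-sing}

We now finish the proof of Theorem \ref{general}. Let $\nu\to0$ along a sequence for which $T_\nu$, the profiles and the solutions converge. We obtain an analytic solution on $[0,T)$ with all the above bounds, with $\mu=1$ for $t\ge1/(3\delta)$, and with $d(T)=0$.

The $C^{1/2}$ bounds in (ii) follow from \eqref{hyp} and \eqref{bulk}. On the real axis $|U_t|+|r_t|\lesssim\min(1,T-t)^{-1/2}$, so $U$, $v_j$ and $\lambda_1$ are $C^{1/2}$ in $(x,t)$ up to $t=T$. By \eqref{phi}, $f(T,\cdot)$ is analytic except possibly at those points $X_k(T)$ that are real. There are between one and $n$ of them per period. We shall see that each of them is singular. By Remark \ref{uniq}, $T$ is then the lifespan.

\subsection{The singular time}

Let $\gamma(t)$ be the mean of $\alpha(x,t)-x$ over a real period. We have $\alpha_t=-\lambda_1\alpha_x$,  $\lambda_1=-i+O(\delta_1)$ and $|\alpha_x|\lesssim\rho^{-1/2}$. So $\gamma'=i+O(\delta_1)$ and $\gamma=it+O(\delta)$.

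On the upper boundary, integration of $J=1-t\psi(\alpha)+O(\delta)$ gives
\[
z=\alpha-it\psi(\alpha)+c(t)+O(\delta)
\]
for some $c(t)$. By Cauchy's theorem, $2\pi n\gamma=\int(\alpha-z)\,dz=\int(\alpha-z)\,d\alpha$ over a period of that boundary. Hence $c=-it+O(\delta)$.

At $X_k$, for $t\ge1/(3\delta)$, we have $\alpha=2\pi k+ia+O(\delta)$ and $tAe^a=1$. Therefore
\[
X_k(t)=2\pi k-i\big(\log(At)+t+1\big)+O(\delta).
\]
Taking $t=T$ gives $ATe^{T+1}=1+O(\delta)$.

\subsection{The curvature}

Fix $k$ such that $x_*=X_k(T)$ is real. From here on we work near $(x_*,T)$, and constants may depend on $\delta$, except in terms written $O(\delta)$. Let $\lambda_*=\lambda_1(x_*,T)$. Since $J$ vanishes at $X_k$, the proof of Lemma \ref{geo} gives $X_k'=\lambda_1(X_k,t)$. Hence
\begin{equation}\label{X}
i(x-X_k(t))=\varpi+O(|\varpi|^{3/2}),\qquad \rho\approx|\varpi| .
\end{equation}
By \eqref{beta}, the label of $X_k(t)$ is Lipschitz in $t$. Its limit $\alpha_*$ satisfies $T\psi(\alpha_*)=1+O(\delta)$.

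\begin{lemma}\label{holder}
For $z\in\cG^+(t)$ put $\epsilon=|z-X_k(t)|^{1/2}+T-t$. Each of $W$, $I$, $E$ and $E_\alpha$ equals a constant plus $O(\epsilon^{1/4})$.
\end{lemma}

\begin{proof}
Since $|\alpha_z|\lesssim\varrho^{-1/2}$, we have $|\alpha-\alpha_*|\lesssim\epsilon$. Up to smooth initial terms, the four quantities are the integrals over $s\in[0,t]$ of $W_t$, $\sk$, $(t-s)\tJ_{tt}$ and $(t-s)\p_\alpha\tJ_{tt}$. By \eqref{Jtt} and Lemma \ref{disc}, these integrands are $O((t-s)^{-3/4})$. So the times with $T-s\le C\epsilon$ contribute $O(\epsilon^{1/4})$.

At earlier times, for large $C$, the functions $W_t$, $\sk$ and $\tJ_{tt}$ are holomorphic and $O((T-s)^{-3/4})$ on the disc of radius $c\delta(T-s)$ around $\alpha_*$, and $\alpha$ lies in the inner half of this disc. Replacing $(\alpha,t)$ by $(\alpha_*,T)$ changes each integrand by $O(\epsilon(T-s)^{-7/4})$. The integral of this is again $O(\epsilon^{1/4})$.
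\end{proof}

By Lemma \ref{holder} and \eqref{xi}, for real $x$ we have
\[
\xi-2\pi k=c_*(x-X_k)\big(1+O(|\varpi|^{1/8})\big),\qquad c_*=1+O(\delta).
\]
We also have $\Re B_1'>0$ in $\cC_1$, so a Taylor expansion at $\beta=2\pi k$ gives
\[
B_1'(\beta)=\big(2i(\xi-2\pi k)\big)^{1/2}\big(1+O(|\varpi|^{1/2})\big).
\]
We insert these relations and \eqref{X} into $w_1=We^{-I}/\big((1+E)B_1'(\beta)\big)$, and use \eqref{W}. This yields
\begin{equation}\label{w1}
2w_1=C_*\varpi^{-1/2}+O(|\varpi|^{-3/8}),\qquad C_*=-\frac{\sqrt2}{\Lambda T}\,(1+O(\delta)).
\end{equation}
Since $f_{xx}=2\Re w_1$, this is \eqref{curv}.

\subsection{The current}

We treat the upper plasma. A star as subscript denotes the value at $(x_*,T)$. Integrating (A4) vertically gives $|\omega|\lesssim\log(2/\rho)$ on the front. For each of the two fields put $\Psi=Z_z^2\tb$. By \eqref{bb} and \eqref{w1}, on the real axis,
\[
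\Psi-\Psi^*=-2i\Re\big((v_*-\lambda_*)C_*\varpi^{-1/2}\big)+R,\qquad R=O(|\varpi|^{-3/8}).
\]
Cauchy's inequality in $\cB$ gives $R_x=O(|\varpi|^{-3/2})$, and Lemma \ref{rh} gives $\Psi=P(\Psi-\Psi^*)+O(\rho^{-1/4})$.

We compute $P$ by the Hilbert transform on the real line, with a cutoff near $x_*$. The distant part contributes $O(1)$. The remainder $R$ contributes $O(|\varpi|^{-3/8}\log(1/|\varpi|))$: use the bound on $R_x$ within distance $|\varpi|^{9/8}$ of $x$, and the bound on $R$ elsewhere. Finally $\varpi^{-1/2}$ is holomorphic for $\Im x<0$, so up to $O(1)$ the projection removes it and keeps its conjugate. Since $\overline\Psi=Y_z^2b$, we obtain
\[
Y_z^2\,b_j=i(v_{j*}-\lambda_*)C_*\varpi^{-1/2}+O(|\varpi|^{-2/5}).
\]
On the front, \eqref{vort} therefore reads
\[
(\p_t+v_2\p_x)\omega_1=-(\p_t+v_1\p_x)\omega_2=2\Im(b_2\bar b_1)=\frac{\Gamma}{|\varpi|}+O(|\varpi|^{-9/10}),
\]
where
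\[
\Gamma=\frac{2\,|\Im\lambda_*|\,(v_{1*}-v_{2*})\,|C_*|^2}{(1+f_{x*}^2)^2}.
\]

Follow the characteristic of $\p_t+v_j\p_x$ backward from $(x,t)$ for a time $s$, and call $\varpi(s)$ the value of $\varpi$ there. For $s$ below a fixed small number,
\[
|\varpi(s)|\approx|\varpi|+s,\qquad |\varpi(s)|=|\lambda_*-v_{j*}|\,s+O\big(|\varpi|+s^{3/2}\big).
\]
Integrating in $s$, we find
\[
\curl H^+=\frac{\omega_1-\omega_2}2=\frac\Gamma2\Big(\frac1{|\lambda_*-v_{1*}|}+\frac1{|\lambda_*-v_{2*}|}\Big)\log\frac1{|\varpi|}+O(1).
\]
Since $v_{1*}-v_{2*}=2\uH^++O(\delta)$, this is \eqref{curr}. The symmetry $y\mapsto-y$ reverses the sign of the curl and gives the result for the lower plasma. Theorems \ref{general} and \ref{main} are proved.

\section{Conclusion and perspectives}

A magnetic field below the Syrovatski\u\i\ threshold delays the breakdown of a perturbed sheet, through the smaller growth rate $\sigma$. It neither prevents the breakdown nor changes the exponent $3/2$. It also produces a singularity with no counterpart for irrotational vortex sheets, since the current density becomes unbounded inside the plasma.

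The result has two limitations. First, our plasmas have infinite depth. Walls, as in \cite{Pi}, would add reflected terms that act during the whole evolution, and we have not treated them. Second, our perturbations depend on one horizontal direction only. The factorization $\Delta=4\p_\zeta\p_\eta$, on which Section \ref{s-ell} rests, is not available for fully three-dimensional ones.

We do not address what happens after time $T$. For vortex sheets, the regularity theorems of \cite{Le,Wu} exclude a continuation with H\"older continuous tangent and strength. It would be interesting to know whether the same holds when Alfv\'en waves are present.

\begin{thebibliography}{CMST}
\bibitem[BCS]{BCS} G. Baker, R. E. Caflisch, M. Siegel, Singularity formation during Rayleigh--Taylor instability, \emph{J. Fluid Mech.} 252 (1993), 51--78.
\bibitem[CBT]{CBT} S. J. Cowley, G. R. Baker, S. Tanveer, On the formation of Moore curvature singularities in vortex sheets, \emph{J. Fluid Mech.} 378 (1999), 233--267.
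\bibitem[CL]{CL} Y. Cai, Z. Lei, Global current-vortex sheets in the two-dimensional ideal incompressible MHD, arXiv:2410.20782.
\bibitem[CMST]{CMST} J.-F. Coulombel, A. Morando, P. Secchi, P. Trebeschi, A priori estimates for 3D incompressible current-vortex sheets, \emph{Comm. Math. Phys.} 311 (2012), 247--275.
\bibitem[CO1]{CO1} R. E. Caflisch, O. F. Orellana, Long time existence for a slightly perturbed vortex sheet, \emph{Comm. Pure Appl. Math.} 39 (1986), 807--838.
\bibitem[CO2]{CO2} R. E. Caflisch, O. F. Orellana, Singular solutions and ill-posedness for the evolution of vortex sheets, \emph{SIAM J. Math. Anal.} 20 (1989), 293--307.
\bibitem[COS]{COS} R. E. Caflisch, O. F. Orellana, M. Siegel, A localized approximation method for vortical flows, \emph{SIAM J. Appl. Math.} 50 (1990), 1517--1532.
\bibitem[DR]{DR} J. Duchon, R. Robert, Global vortex sheet solutions of Euler equations in the plane, \emph{J. Differential Equations} 73 (1988), 215--224.
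\bibitem[HT]{HT} J. K. Hunter, J. B. Thoo, On the weakly nonlinear Kelvin--Helmholtz instability of tangential discontinuities in MHD, \emph{J. Hyperbolic Differ. Equ.} 8 (2011), 691--726.
\bibitem[Jo]{Jo} F. John, Formation of singularities in one-dimensional nonlinear wave propagation, \emph{Comm. Pure Appl. Math.} 27 (1974), 377--405.
\bibitem[Kr]{Kr} R. Krasny, A study of singularity formation in a vortex sheet by the point-vortex approximation, \emph{J. Fluid Mech.} 167 (1986), 65--93.
\bibitem[La]{La} P. D. Lax, Development of singularities of solutions of nonlinear hyperbolic partial differential equations, \emph{J. Math. Phys.} 5 (1964), 611--613.
\bibitem[Le]{Le} G. Lebeau, R\'egularit\'e du probl\`eme de Kelvin--Helmholtz pour l'\'equation d'Euler 2d, \emph{ESAIM Control Optim. Calc. Var.} 8 (2002), 801--825.
\bibitem[LX]{LX} S. Liu, Z. Xin, Local well-posedness of the incompressible current-vortex sheet problems, arXiv:2309.03534.
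\bibitem[MNS]{MNS} C. Matsuoka, K. Nishihara, T. Sano, Nonlinear dynamics of non-uniform current-vortex sheets in magnetohydrodynamic flows, \emph{J. Nonlinear Sci.} 27 (2017), 531--572.
\bibitem[Mo1]{Mo1} D. W. Moore, The spontaneous appearance of a singularity in the shape of an evolving vortex sheet, \emph{Proc. Roy. Soc. London A} 365 (1979), 105--119.
\bibitem[Mo2]{Mo2} D. W. Moore, Numerical and analytical aspects of Helmholtz instability, in \emph{Theoretical and Applied Mechanics} (Proc. XVI ICTAM, 1984), North-Holland.
\bibitem[Pi]{Pi} O. Pierre, Analytic current-vortex sheets in incompressible magnetohydrodynamics, arXiv:1603.05114.
\bibitem[SSBF]{SSBF} C. Sulem, P.-L. Sulem, C. Bardos, U. Frisch, Finite time analyticity for the two and three dimensional Kelvin--Helmholtz instability, \emph{Comm. Math. Phys.} 80 (1981), 485--516.
\bibitem[SWZ]{SWZ} Y. Sun, W. Wang, Z. Zhang, Nonlinear stability of the current-vortex sheet to the incompressible MHD equations, \emph{Comm. Pure Appl. Math.} 71 (2018), 356--403.
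\bibitem[Sy]{Sy} S. I. Syrovatski\u\i, The stability of tangential discontinuities in a magnetohydrodynamic medium, \emph{Zh. Eksp. Teor. Fiz.} 24 (1953), 622--629.
\bibitem[Ve]{Ve} I. N. Vekua, \emph{New Methods for Solving Elliptic Equations}, North-Holland, 1967.
\bibitem[Wu]{Wu} S. Wu, Mathematical analysis of vortex sheets, \emph{Comm. Pure Appl. Math.} 59 (2006), 1065--1206.
\end{thebibliography}

\end{document}
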